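\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{Explicit binary erasure list-decodable codes\\ beyond the $\eps^2$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random binary codes of rate close to $\eps$ can be list decoded after an adversary erases all but an $\eps$ fraction of the bits. For constant $\eps$, explicit constructions have been limited to rate $O(\eps^2)$ for more than twenty years. We construct explicit binary codes of rate $\Omega(\eps^2\log(1/\eps))$ for this problem.

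We also treat every erasure fraction $p\in(0,1)$. We obtain explicit binary codes of rate arbitrarily close to $1-2p$ when $p\le 1/4$, and to $2(1-\sqrt p)^2$ when $p\ge1/4$. The redundancy is thus always within a factor of about two of the optimum, whereas earlier constructions lose a factor of order $\log(1/p)$ for small $p$. All of our codes have constant list size, and can be constructed, encoded and list decoded in deterministic polynomial time.

Both results come from one list-recovery theorem for subcodes of algebraic-geometry codes. To prove it, we carry the hidden-derivative interpolation of (Brakensiek, Chen, Putterman, Zhang and Zheng, 2026) over to curves, and we take the number of derivatives to be a constant fraction of the characteristic.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{binary code} of length $n$ is a set $\cC\subseteq\{0,1\}^n$, and its \emph{rate} is $(\log_2|\cC|)/n$. In \emph{list decoding}, an adversary corrupts a codeword and the receiver must name a short list that contains it. Here the corruptions are erasures. We call $\cC$ \emph{$(p,L)$-erasure list-decodable} if, whenever the values of at least $(1-p)n$ coordinates are specified, at most $L$ codewords are consistent with them. The best possible rate is known~\cite{Gur03}.

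\begin{theorem}[Erasure list-decoding capacity]\label{thm:cap}
Let $p\in(0,1)$, and let $\gamma>0$ be small.
\begin{enumerate}
\item There are arbitrarily long $(p,O(1/\gamma))$-erasure list-decodable binary codes of rate $1-p-\gamma$.
\item A $(p,L)$-erasure list-decodable binary code of rate $1-p+\gamma$ has $L\ge2^{\Omega(\gamma n)}$.
\end{enumerate}
\end{theorem}

The codes in the first part are random. The same is true of the codes that reach the capacity $1-H(p)$ for bit flips, where $H$ is the binary entropy function. For bit flips, Li and Wootters~\cite{LW21} showed that a random linear code with gap $\gamma$ to capacity has list size at most $H(p)/\gamma+2$, and they closed by asking for explicit binary codes that achieve capacity.

The question of explicit constructions is wide open even for erasures, and there the known rates do not have the right order of magnitude at either end of the range. When $p=1-\eps$ the optimal rate is $\eps$, while explicit codes reach only about $\eps^2$. When $p$ is small the optimal redundancy (one minus the rate) is $p$, while explicit codes need about $p\log(1/p)$.

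\paragraph{Our contributions.}
We improve both ends, and the range between them.
\begin{itemize}
\item \textbf{Rate beyond $\eps^2$.} For every constant $\eps$, we give explicit binary codes of rate $\Omega(\eps^2\log(1/\eps))$ that can be list decoded from a $1-\eps$ fraction of erasures. As far as we know, these are the first explicit asymptotically good binary codes whose rate in this problem is $\omega(\eps^2)$.

\item \textbf{Redundancy within a factor two of optimal.} For every $p$, we give explicit binary codes with redundancy at most $2p+\gamma$, and less than that when $p>1/4$. As far as we know, redundancy $O(p)$ had not been achieved explicitly.

\item \textbf{List recovery from very large lists.} The outer code in both constructions is a subcode of an algebraic-geometry code over $\F_q$. It can be decoded from input lists whose sizes vary arbitrarily from one position to the next. At rate about $1/\sqrt q$, each input list may contain a constant fraction of the whole alphabet.
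\end{itemize}

Our codes do not reach capacity, so the question of~\cite{LW21} remains open, for erasures as well as for bit flips. The codes are not linear. Their list sizes and the exponents of their running times are constants, but very large ones, and we have not tried to optimize them.

\subsection{Outline of paper}
In \S\ref{sec:prev} we describe earlier work and state our results. In \S\ref{sec:outer} we prove the list-recovery theorem, Theorem~\ref{thm:outer}. We derive the low-rate binary codes from it in \S\ref{sec:low}, and the codes for general $p$ in \S\ref{sec:general}. Appendix~\ref{app:pre} assembles an auxiliary code from standard parts.

\subsection{Notation}
We write $z_+=\max(z,0)$. A family of codes is \emph{explicit} if a deterministic algorithm, given the block length and a message, computes the codeword in time polynomial in the block length. It is \emph{efficiently list-decodable from a $p$ fraction of erasures} if it is $(p,L)$-erasure list-decodable for some $L$ independent of the block length, and a deterministic polynomial-time algorithm finds the list. All parameters other than the block length and the dimension are constants.

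A \emph{box} is a product $S_1\times\dots\times S_N$ of nonempty subsets of the alphabet, which we call its \emph{sides}. \emph{List recovery} is the task of finding all codewords in a given box.

For a divisor $B$ of a function field of genus $g$, we write $\cL(B)$ for its Riemann--Roch space. Its dimension is at least $\deg B+1-g$, with equality when $\deg B\ge2g-1$. We refer to~\cite{Sti09} for background.

\section{Previous Work and Our Results}\label{sec:prev}

\subsection{Binary erasure list-decodable codes}
Guruswami~\cite{Gur03} proved Theorem~\ref{thm:cap} and constructed binary codes of rate $\Omega(\eps^2/\log(1/\eps))$ for a $1-\eps$ fraction of erasures. The rate $\eps^2$ was identified as a barrier in that work and by Guruswami and Indyk~\cite{GI02}. To our knowledge, $\Omega(\eps^2)$ has remained the best explicit rate for constant $\eps$. Ben-Aroya, Doron and Ta-Shma~\cite{BDT20} obtained rate $\eps^{1+\gamma}$, with very small lists, but their result requires $\eps$ to be polynomially small in the message length. It therefore does not give codes of constant rate.

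There are two standard routes to explicit codes. The first goes through the minimum distance: relative distance $\delta$ allows list decoding from any erasure fraction below $2\delta$. With the codes of Ta-Shma~\cite{TS17} this gives rate $\eps^{2+o(1)}$. For small $p$, the Hamming bound forces redundancy $\Omega(p\log(1/p))$ on this route.

The second route is concatenation. Suppose that an inner block is useless once a fraction $z$ of it has been erased. The adversary can spoil a fraction $p/z$ of the blocks, which leads to the rate $(1-z)(1-p/z)$. Multilevel concatenation, which Guruswami and Rudra~\cite{GR09} used to reach the Blokh--Zyablov bound for bit flips, improves this. The erasure form of that bound is
\[
R_{\mathrm{BZ}}(p)=\int_p^1\Big(1-\frac pz\Big)\,dz=1-p+p\ln p .
\]
We use it only as a yardstick. It has redundancy $p\ln(e/p)$, and $R_{\mathrm{BZ}}(1-\eps)\sim\eps^2/2$.

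\subsubsection{Our results for binary codes}

\begin{theorem}\label{thm:low}
There is an absolute constant $c>0$ such that, for every $\eps\in(0,1)$, there is an explicit infinite family of binary codes of rate at least $c\,\eps^2\log_2(1/\eps)$ that is efficiently list-decodable from a $1-\eps$ fraction of erasures.
\end{theorem}

\begin{theorem}\label{thm:general}
Let $p\in(0,1)$ and $\gamma>0$, and put
\[
R^*(p)=\begin{cases}1-2p&\text{if }p\le1/4,\\ 2(1-\sqrt p)^2&\text{if }p\ge1/4.\end{cases}
\]
There is an explicit infinite family of binary codes of rate at least $R^*(p)-\gamma$ that is efficiently list-decodable from a $p$ fraction of erasures.
\end{theorem}

We have $R^*(p)\ge1-2p$ for all $p$, because $2(1-\sqrt p)^2-(1-2p)=(1-2\sqrt p)^2$. We also have $R^*(p)>R_{\mathrm{BZ}}(p)$ for all $p$. For $p\le1/4$ this says that $\ln(1/p)>1$. For $p\ge1/4$, put $y=p^{-1/2}>1$. Then $(R^*-R_{\mathrm{BZ}})/p=y^2-4y+3+2\ln y$, which vanishes at $y=1$ and has derivative $2(y-1)^2/y$. For example, $R^*(0.1)=0.8$ while $R_{\mathrm{BZ}}(0.1)\approx0.67$.

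\begin{remark}
Erasure list-decodable codes are equivalent to strong dispersers with one output bit (see~\cite{BDT20}). In that language, Theorem~\ref{thm:low} gives explicit strong dispersers for $K$-bit sources of constant min-entropy, with error $\eps$ and $O(K/(\eps^2\log(1/\eps)))$ seeds.
\end{remark}

\subsection{List recovery of algebraic codes}
The algorithm of Guruswami and Sudan~\cite{GS99} list recovers a Reed--Solomon or algebraic-geometry code of length $N$ and degree $k$ from boxes with sides smaller than $N/k$. Koetter and Vardy~\cite{KV03} showed how to handle unequal information at different positions by varying the multiplicities.

Recently, Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26} list decoded Reed--Solomon codes over prime fields up to capacity. Their method interpolates a differential equation satisfied by the message. Jeronimo~\cite{Jer26} refined it and extended it to input lists of bounded size; see also~\cite{HKS26}. In these results the characteristic is at least the block length, and the number of derivatives is a constant. We need the opposite regime, in which the field is fixed and the input lists are nearly as large as the field.

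\subsubsection{Our result for list recovery}

\begin{theorem}\label{thm:outer}
Fix a prime $r$ and $\delta\in(0,1)$, and let $q=r^2$. There is a constant $L$ for which the following holds. Let $t$ be sufficiently large, put $G=r^t$ and $N=(r-1)G$, and let $k$ be an integer with $3G\le k<N$. There is an explicit code $\cC\subseteq\F_q^N$ with
\[
\log_q|\cC|\ge(1-\delta)(k-2G),
\]
and a deterministic polynomial-time algorithm that takes a box with sides of sizes $\ell_1,\dots,\ell_N$ and outputs at most $L$ codewords. The output includes every codeword in the box, provided that there are integers $1\le d\le\delta r/16$ and $1\le u\le r$ with
\begin{equation}\label{eq:cond}
\sum_{i=1}^N\Big(\ln\frac{du}{\ell_i}-3\Big)_+\ >\ k(\ln d+2u+3)+7dG .
\end{equation}
\end{theorem}

We use two choices of parameters. With $u=1$ and $d=\Theta(r)$, condition~\eqref{eq:cond} holds, up to lower-order terms, when the average of $\min(1,2\log_q\ell_i)$ is below $1-k/N$. This gives Theorem~\ref{thm:general}. With $k=3G$ and $d=u=\Theta(\varphi r)$, the condition holds when a fraction $\varphi$ of the sides have size at most a small constant times $\varphi^2q$. One code satisfies this for all $\varphi$ at once, and this gives Theorem~\ref{thm:low}.

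\section{List recovery from large lists}\label{sec:outer}
This section proves Theorem~\ref{thm:outer}. We first recall the idea on which the proof is built.

\subsection{The approach of \cite{BCPZZ26}}
Let $f$ be a power series in $T$ over a field of characteristic $r>d$, and write $f^{(j)}$ for its $j$th derivative. The series $\sum_{j=0}^d(-T)^jf^{(j)}/j!$ has derivative $(-T)^df^{(d+1)}/d!$, so its coefficients of $T,\dots,T^d$ vanish. Hence, for some power series $E$,
\begin{equation}\label{eq:taylor}
f=f(0)-\sum_{j=1}^d\frac{(-T)^j}{j!}f^{(j)}+T^{d+1}E .
\end{equation}
The insight of~\cite{BCPZZ26} is that, by~\eqref{eq:taylor}, the single value $f(0)$ already constrains the tuple $(f,f',\dots,f^{(d)})$ to high order. So few linear conditions on a polynomial $Q$ are needed to make $Q(f,f',\dots,f^{(d)})$ vanish to high order at $T=0$. To count these conditions, they bound a weighted degree of $Q$ and compare numbers of monomials with volumes of simplices. We take all of these ideas from them.

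Two further things are needed here. The first is a count that loses only an additive constant per position, uniformly in $d$, and that accounts for the poles created by differentiation on a curve. This is Lemma~\ref{lem:interp}.

The second concerns root finding. In fixed characteristic, a differential equation can have exponentially many solutions. We show in Lemma~\ref{lem:jets} that the solutions nevertheless have few distinct expansions at each point. We then restrict the messages so that their expansions form a word of a list-recoverable code. The idea of restricting local expansions to prune the output of an algebraic decoder is due to Guruswami and Xing~\cite{GX12}.

\subsection{The curves}
We use the tower of Garcia and Stichtenoth~\cite{GS96}. For the algorithms, see~\cite{SAKSD01,Hes02}.

\begin{fact}\label{fact:tower}
Fix a prime $r$ and let $q=r^2$. For each $t\ge1$ there is a function field $F$ over $\F_q$, separable of degree $r^{t-1}$ over $\F_q(x)$, with the following properties.
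\begin{enumerate}
\item Its genus $g$ is at most $G=r^t$.
\item The function $x$ has a single pole $P_\infty$, which is a rational place.
\item There are $N=(r-1)G$ other rational places $P_1,\dots,P_N$ such that $T=x-x(P_i)$ is a local parameter at $P_i$.
\item A basis of $\cL(aP_\infty)$, and the first $a'$ terms of the expansions of its elements at each $P_i$, can be computed deterministically in time polynomial in $N$, $a$ and $a'$.
\end{enumerate}
\end{fact}

Derivatives in $F$ are taken with respect to $x$. At each $P_i$ they agree with derivatives with respect to $T$.

\begin{lemma}\label{lem:poles}
There is an effective divisor $\fD$ of degree at most $6G$ such that $f^{(j)}\in\cL(kP_\infty+j\fD)$ for all $f\in\cL(kP_\infty)$ and all $j\ge0$.
\end{lemma}
\begin{proof}
Let $(dx)_0$ be the zero divisor of the differential $dx$, and put $\fD=P_\infty+2(dx)_0$. The only possible pole of $dx$ is $P_\infty$, with order at most $r^{t-1}+1$. So $\deg(dx)_0\le2g-1+r^{t-1}\le3G-1$, and $\deg\fD\le6G$.

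Let $h\in F$, and let $v_P$ denote the valuation at a place $P$. If $P$ is outside the support of $\fD$, then $v_P(dx)=0$, so $h'$ is regular at $P$ whenever $h$ is. If $P$ is in the support, then $v_P(h')\ge v_P(h)-1-v_P(dx)$, and $1+v_P(dx)$ is at most the coefficient of $P$ in $\fD$. The lemma follows by induction on $j$.
\end{proof}

\subsection{Interpolation}
Given $d\ge1$, put
\[
\theta=d(d+1),\qquad W=d\theta,\qquad V=\frac{W^d}{(d!)^2}.
\]
For $\be\in\mathbb{R}_{\ge0}^d$, write $|\be|=\sum_je_j$ and $\wt(\be)=\sum_jje_j$. Thus $V$ is the volume of the simplex $\wt(\be)\le W$. Define
\[
\cE=\big\{\be\in\mathbb{Z}_{\ge0}^d:\ \wt(\be)\le W,\ \ |\be|\le\theta(\ln d+3)\big\}.
\]

\begin{lemma}\label{lem:count}
We have $|\cE|\ge V/2$. Moreover, for every integer $s$, at most $V\exp(s/\theta+1/2)$ vectors $\be\in\mathbb{Z}_{\ge0}^d$ satisfy $\wt(\be)\le W+s$.
\end{lemma}
\begin{proof}
A uniform point $\mathbf{y}$ of the simplex $\wt\le W$ can be written as $y_j=WU_j/j$, where $U$ is uniform on $\{U\ge0:\sum_jU_j\le1\}$. Each $U_j$ has mean $1/(d+1)$ and variance at most $1/(d+1)^2$, and distinct coordinates are negatively correlated. So $|\mathbf{y}|$ has mean at most $\theta(\ln d+1)$ and variance at most $\theta^2\pi^2/6$. By Chebyshev's inequality, $|\mathbf{y}|\le\theta(\ln d+3)$ with probability at least $1-\pi^2/24>1/2$. Every such $\mathbf{y}$ lies in a cube $\be+[0,1)^d$ with $\be\in\cE$. This proves the first claim.

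For the second claim we may assume $W+s\ge0$. The cubes $\be+[0,1)^d$ with $\wt(\be)\le W+s$ are disjoint and lie in the simplex $\wt\le W+s+\theta/2$. That simplex has volume
\[
V\Big(1+\frac{s+\theta/2}{W}\Big)^d\le V\exp(s/\theta+1/2).\qedhere
\]
\end{proof}

For $Q\in F[Y_0,\dots,Y_d]$ and $f\in F$, write $Q[f]=Q(f,f',\dots,f^{(d)})$.

\begin{lemma}\label{lem:interp}
Let $1\le d<r$ and $1\le u\le r$. Let $S_1\times\dots\times S_N\subseteq\F_q^N$ be a box with $|S_i|=\ell_i$, and suppose that $I=\{i:\ln(du/\ell_i)>3\}$ is nonempty. In polynomial time one can find a nonzero $Q\in F[Y_0,\dots,Y_d]$ of total degree at most $6r^3$, with coefficients in $\cL(aP_\infty)$ for $a=G+2\theta|I|$, that has the following property. If~\eqref{eq:cond} holds, then $Q[f]=0$ for every $f\in\cL(kP_\infty)$ such that $f(P_i)\in S_i$ for all $i$.
\end{lemma}
\begin{proof}
We look for $Q$ of the form
\[
Q=\sum_{0\le e_0<2u\theta}\ \sum_{\be\in\cE}A_{e_0,\be}\,Y_0^{e_0}Y_1^{e_1}\cdots Y_d^{e_d},\qquad A_{e_0,\be}\in\cL(aP_\infty).
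\]
The total degree is at most $\theta(2u+\ln d+3)\le6r^3$. By Lemma~\ref{lem:count}, these polynomials form an $\F_q$-space of dimension at least
\begin{equation}\label{eq:unknowns}
2\theta|I|\cdot2u\theta\cdot V/2=2u\theta^2V|I| .
\end{equation}

For $i\in I$, put $\mu_i=\lfloor\theta\ln(du/\ell_i)\rfloor$. For each $z\in S_i$, expand the coefficients of $Q$ at $P_i$, substitute
\begin{equation}\label{eq:subst}
Y_0=z-\sum_{j=1}^d\frac{(-T)^j}{j!}Y_j+T^{d+1}E
\end{equation}
with a new variable $E$, and require the result to vanish modulo $T^{\mu_i}$. These are homogeneous linear conditions on $Q$, one for each monomial $T^\tau E^hY_1^{e_1}\cdots Y_d^{e_d}$ with $\tau<\mu_i$ that can occur.

To count those monomials, give $T$ weight $-1$, give $Y_j$ weight $j$, and give $E$ weight $d+1$. Every term of~\eqref{eq:subst} has weight $0$, and the expansions of the coefficients contain only nonnegative powers of $T$. So every monomial that occurs has weight at most $W$, which means that
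\[
\wt(\be)\le W+\tau-(d+1)h .
\]
By Lemma~\ref{lem:count}, the number of conditions for the pair $(i,z)$ is at most
\[
\sqrt e\,V\sum_{0\le\tau<\mu_i}e^{\tau/\theta}\sum_{h\ge0}e^{-h/d}
\ \le\ \sqrt e\,V\cdot\theta e^{\mu_i/\theta}\cdot(d+1)
\ \le\ \frac{\sqrt e\,u\theta^2V}{\ell_i}.
\]
Summing over $i\in I$ and $z\in S_i$ gives at most $\sqrt e\,u\theta^2V|I|$ conditions, which is less than~\eqref{eq:unknowns}. So a nonzero $Q$ exists. The linear system has $O(N)$ equations and unknowns, and we can write it down and solve it in polynomial time.

Now suppose that~\eqref{eq:cond} holds, and let $f$ be as in the statement. By~\eqref{eq:taylor} and the conditions for $z=f(P_i)$, the function $Q[f]$ vanishes to order at least $\mu_i$ at $P_i$, for each $i\in I$. By~\eqref{eq:cond},
\[
\sum_{i\in I}\mu_i\ \ge\ \theta\sum_{i\in I}\ln\frac{du}{\ell_i}-|I|\ >\ 2\theta|I|+k\theta(\ln d+2u+3)+7WG .
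\]
On the other hand, Lemma~\ref{lem:poles} shows that the pole divisor of $Q[f]$ is at most
\[
\big(a+k\theta(\ln d+2u+3)\big)P_\infty+W\fD .
\]
This has degree at most $2\theta|I|+k\theta(\ln d+2u+3)+7WG$. A nonzero function has as many zeros as poles, so $Q[f]=0$.
\end{proof}

\subsection{The solutions have few local expansions}
The next lemma makes no separability or nonsingularity assumption on $Q$. This matters because the degree of $Q$ may exceed the characteristic. The proof follows the root-finding recursion of Roth and Ruckenstein~\cite{RR00}, in the spirit of the Newton polygon method for differential equations.

\begin{lemma}\label{lem:jets}
Let $q$ be a power of a prime $r>d$. Let $Q\in\F_q[[T]][Y_0,\dots,Y_d]$ be nonzero, of total degree at most $D$, and let $\Lambda\ge1$. There is a set $J\subseteq\F_q^\Lambda$ with
\[
|J|\le(q\Lambda+1)^D\,q^{\,d\Lambda/r+dD}
\]
that contains $(c_0,\dots,c_{\Lambda-1})$ for every $f=\sum_sc_sT^s\in\F_q[[T]]$ with $Q[f]=0$. If $q$, $D$ and $\Lambda$ are constants and some coefficient of $Q$ has order at most $a$, then $J$ can be computed from $Q\bmod T^{a+O(1)}$ in time polynomial in $a$.
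\end{lemma}
\begin{proof}
Let $\partial=T\frac{d}{dT}$. Then $T^jf^{(j)}=\partial(\partial-1)\cdots(\partial-j+1)f$. So an invertible linear change of variables over $\F_q((T))$, followed by multiplication by a power of $T$, turns $Q[f]=0$ into an equation $Q_0(f,\partial f,\dots,\partial^df)=0$. Here $Q_0$ is a polynomial in $Z=(Z_0,\dots,Z_d)$ of degree at most $D$, and it is \emph{primitive}: its coefficients lie in $\F_q[[T]]$ and are not all divisible by $T$. With $w_s=(1,s,\dots,s^d)\in\F_q^{d+1}$, the equation reads
\[
Q_0\Big(\sum_{s\ge0}c_sw_sT^s\Big)=0 .
\]

Given any sequence $c_0,c_1,\dots$, define
\[
Q_{s+1}(Z)=T^{-\nu_s}\,Q_s(c_sw_s+TZ),
\]
where $\nu_s$ is chosen to make $Q_{s+1}$ primitive. Let $\overline Q_s$ be the reduction of $Q_s$ modulo $T$, let $D_s$ be its degree, and let $\Phi_s$ be its homogeneous part of degree $D_s$. These depend only on $c_0,\dots,c_{s-1}$. Let $J$ be the set of sequences of length $\Lambda$ such that
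\begin{equation}\label{eq:root}
\overline Q_s(c_sw_s)=0\qquad\text{for all }s<\Lambda .
\end{equation}
If $f$ is a solution, then by induction $Q_s$ vanishes at $\sum_{i\ge s}c_iw_iT^{i-s}$, and reducing modulo $T$ gives~\eqref{eq:root}. It remains to count the sequences in $J$. For each of them, \eqref{eq:root} implies $D_s\ge1$ for all $s<\Lambda$.

\emph{The degrees do not increase.} Write $Q_s(c_sw_s+TZ)=\sum_jT^jH_j(Z)$, where $H_j$ is the homogeneous part of degree $j$ of $Q_s(c_sw_s+Z)$. Let $j_0$ be the least $j$ with $\overline H_j\ne0$. Then
\[
D_{s+1}\le\nu_s\le j_0\le D_s .
\]
Call step $s$ \emph{steady} if $D_{s+1}=D_s$. At most $D$ steps are not steady. At a steady step all four numbers above are equal, and therefore
\begin{equation}\label{eq:steady}
\overline Q_s(c_sw_s+Z)=\Phi_s(Z)\qquad\text{and}\qquad\Phi_{s+1}=\Phi_s .
\end{equation}

\emph{Most steady steps are forced.} For a nonconstant form $\Phi$, let $U(\Phi)$ be the set of vectors $w$ over $\overline{\F}_q$ such that $\Phi(Z+\lambda w)=\Phi(Z)$ for all $\lambda\in\overline{\F}_q$. This is a proper linear subspace. Call step $s$ \emph{free} if $w_s\in U(\Phi_s)$.

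Suppose that, for the same $c_0,\dots,c_{s-1}$, two values $c\ne c'$ both make step $s$ steady. By~\eqref{eq:steady}, $\Phi_s(Z+(c'-c)w_s)=\Phi_s(Z)$. Since $\Phi_s$ is homogeneous, rescaling $Z$ shows that the step is free. So at a steady step that is not free, $c_s$ is determined by the earlier values.

The steps $s<\Lambda$ split into at most $D$ intervals on which $D_s$ is constant. By~\eqref{eq:steady}, $\Phi_s$ is also constant on each interval. Any $d+1$ vectors $w_s$ with distinct residues $s$ modulo $r$ are linearly independent, by the Vandermonde determinant. So the free steps of an interval lie in at most $d$ residue classes modulo $r$, and there are at most $d\Lambda/r+dD$ free steps in all.

\emph{Counting.} A sequence in $J$ can be reconstructed, from left to right, from two pieces of data. The first is the list of pairs $(s,c_s)$ at the steps that are not steady, for which there are at most $(q\Lambda+1)^D$ choices. The second is the list of values $c_s$ at the steady free steps, in order and padded with zeros. This gives the bound on $|J|$.

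Finally, each $\nu_s$ is at most $D$. So~\eqref{eq:root} can be tested for each of the $q^\Lambda$ sequences using only $Q_0\bmod T^{D\Lambda+1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:outer}}
The last ingredient is a high-rate code that can be list recovered from sides whose size is a small power of the alphabet size. We construct it in Appendix~\ref{app:pre}.

\begin{lemma}\label{lem:pre}
Fix $\eta\in(0,1/4)$ and an alphabet $\Sigma$ with at least two letters. For all sufficiently large $M$ there is an explicit code $\mathcal{P}\subseteq\Sigma^M$ of size at least $|\Sigma|^{(1-4\eta)M}$ with the following property. Every box with sides of size at most $|\Sigma|^\eta$ contains $O(1)$ codewords, and they can be found in deterministic polynomial time.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:outer}]
Put $D=6r^3$. Choose a constant $\Lambda$ so large that
\begin{equation}\label{eq:Lambda}
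(q\Lambda+1)^D\,q^{\,\delta\Lambda/16+rD}\le q^{\,\delta\Lambda/8},
\end{equation}
and let $M=\lfloor(k-2G)/\Lambda\rfloor<N$. Let $\mathcal{P}\subseteq(\F_q^\Lambda)^M$ be the code of Lemma~\ref{lem:pre} with $\eta=\delta/8$.

\emph{Encoding.} Consider the linear map $\cL(kP_\infty)\to(\F_q^\Lambda)^M$ that records the first $\Lambda$ terms of the expansions at $P_1,\dots,P_M$. Its kernel is the Riemann--Roch space of a divisor of degree $k-M\Lambda\ge2g$. So the kernel has codimension $M\Lambda$, and the map is onto. Compute a linear right inverse $y\mapsto f_y$, and define
\[
\cC=\{(f_y(P_1),\dots,f_y(P_N)):y\in\mathcal{P}\}.
\]
Since $k<N$, distinct words $y$ give distinct codewords. Hence
\[
\log_q|\cC|\ge(1-\delta/2)M\Lambda\ge(1-\delta)(k-2G)
\]
when $t$ is large.

\emph{Decoding.} Do the following for each of the constantly many pairs $(d,u)$ in the stated ranges for which the set $I$ of Lemma~\ref{lem:interp} is nonempty.
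\begin{enumerate}
\item Compute the polynomial $Q$ of Lemma~\ref{lem:interp}.
\item For each $i\le M$, expand the coefficients of $Q$ at $P_i$, and compute the set $J_i$ of Lemma~\ref{lem:jets}.
\item Find all $y\in\mathcal{P}$ in the box $J_1\times\dots\times J_M$, and output the corresponding codewords of $\cC$. If some $J_i$ is empty, output nothing.
\end{enumerate}
A nonzero element of $\cL(aP_\infty)$ vanishes to order at most $a=O(N)$ at $P_i$, so the second step takes polynomial time. By~\eqref{eq:Lambda} and $d\le\delta r/16$, we have $|J_i|\le(q^\Lambda)^\eta$. So the third step takes polynomial time and outputs $O(1)$ codewords.

Suppose that $(d,u)$ satisfies~\eqref{eq:cond} and that the codeword of $y$ lies in the input box. Then $Q[f_y]=0$ by Lemma~\ref{lem:interp}. By Lemma~\ref{lem:jets}, $y_i\in J_i$ for every $i\le M$, so this codeword is output.
\end{proof}

\section{Binary codes beyond the $\eps^2$ barrier}\label{sec:low}
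We now prove Theorem~\ref{thm:low}. The outer code has rate about $\eps$. Each of its symbols has about $2\log_2(1/\eps)$ bits and is encoded by an inner code of length only $O(1/\eps)$. On average, then, just $O(1)$ bits of each inner block survive. Theorem~\ref{thm:outer} is able to use this small amount of information, however the adversary distributes it.

The inner code must have few columns in any subspace.

\begin{lemma}\label{lem:innerlow}
Let $r\ge2^{21}$ and $b=\lceil2\log_2r\rceil$. There is a $b\times r$ binary matrix of rank $b$ such that, for $0\le j\le b$, every $j$-dimensional subspace of $\F_2^b$ contains at most
\[
B_j=32j^2+6\cdot2^{\,j-b/2}
\]
of its columns, counted with multiplicity.
\end{lemma}
\begin{proof}
Choose the matrix uniformly at random, and note that $r\le2^{b/2}$ and $b\ge42$. The rank is less than $b$ with probability at most $2^{b-r}$.

Let $j\le b/4$. If $3j+1$ columns lie in a $j$-dimensional subspace, they can be ordered so that the last $2j+1$ lie in the span of the first $j$. The probability of this is at most
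\[
r^{3j+1}\,2^{(j-b)(2j+1)}\le2^{(3j+1)b/2-3(2j+1)b/4}=2^{-b/4}.
\]

Let $j>b/4$. The number of columns in a fixed $j$-dimensional subspace is binomial, with mean $\mu\le2^{j-b/2}$. For an integer $s\ge6\mu$, this number is at least $s$ with probability at most $(e\mu/s)^s\le2^{-s}$. Since $B_j\ge6\mu+2b^2$, it exceeds $B_j$ with probability at most $2^{-2b^2}$. There are at most $2^{b^2}$ subspaces in all.

The total failure probability is at most $2^{b-r}+(b/4+1)2^{-b/4}+2^{-b^2}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Choose a prime $r$ with $2^{21}/\eps\le r\le2^{22}/\eps$, and let $q=r^2$ and $b=\lceil\log_2q\rceil$. Take the code of Theorem~\ref{thm:outer} with $\delta=1/2$ and $k=3G$. It has at least $q^{G/2}=r^G$ codewords. Fix any injection $\F_q\to\F_2^b$, and encode each symbol by the matrix of Lemma~\ref{lem:innerlow}, which has constant size. The resulting binary code is explicit. It has length $rN=r(r-1)G$ and rate at least
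\[
\frac{\log_2r}{r(r-1)}\ge2^{-44}\eps^2\log_2(1/\eps).
\]

Suppose that at least $\eps rN\ge2^{21}N$ bits are specified. Let $S_i\subseteq\F_q$ be the set of symbols consistent with the specified bits of block $i$. We may assume that every $S_i$ is nonempty. Define the \emph{rank} of a block to be the rank of the columns that correspond to its specified bits. If block $i$ has rank at least $j$, then $|S_i|\le2^{b-j}\le2q\cdot2^{-j}$.

Let $\varphi_j$ be the fraction of blocks of rank at least $j$. We claim that $\varphi_j\ge2^{10-j/2}$ for some $j\le b$. Otherwise the number of specified bits would be at most
\[
N\sum_{j=0}^b\varphi_jB_j\le2^{10}N\Big(32\sum_{j\ge0}j^22^{-j/2}+6\sum_{j\le b}2^{(j-b)/2}\Big)\le2^{10}N(32\cdot49+6\cdot4)<2^{21}N .
\]

Fix such a $j$ and put $\varphi=\varphi_j$. Then $\varphi N$ of the sets $S_i$ have size at most $2^{-19}\varphi^2q$. Also $\varphi r\ge2^{10-b/2}r\ge2^9$. Take $d=u=\lfloor\varphi r/32\rfloor$, so that $\varphi r/64\le d\le\delta r/16$.

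For each of these $\varphi N$ positions we have $du/|S_i|\ge2^7>e^4$. So the left side of~\eqref{eq:cond} exceeds $\varphi N$. The right side is
\[
3G(\ln d+2d+3)+7dG\le25\,dG\le\tfrac{25}{32}\,\varphi rG<\varphi N .
\]
Thus~\eqref{eq:cond} holds. The algorithm of Theorem~\ref{thm:outer} returns at most $L$ codewords, including all those consistent with the specified bits, and we discard the rest.
\end{proof}

\section{Binary codes for every erasure fraction}\label{sec:general}
To prove Theorem~\ref{thm:general}, we use an inner code in which every set of columns has nearly full rank.

\begin{lemma}\label{lem:innergen}
Let $m\ge b\ge2$. There is a $b\times m$ binary matrix of rank $b$ in which, for every $j$, any $j$ columns have rank at least $\min(j,b)-2\sqrt m$.
\end{lemma}
\begin{proof}
A uniformly random matrix has rank $b$ with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. Fix $j$ columns, and put $\kappa=\min(j,b)$ and $s=\lceil2\sqrt m\rceil$. View the submatrix, or its transpose, as a linear map from $\F_2^\kappa$ to a space of dimension at least $\kappa$. If its rank is at most $\kappa-s$, then it vanishes on an $s$-dimensional subspace. There are at most $4\cdot2^{s(\kappa-s)}$ such subspaces, and the map vanishes on each with probability at most $2^{-s\kappa}$. So some set of columns fails with probability at most $2^m\cdot4\cdot2^{-s^2}<1/4$.
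\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $\zeta=\max(1/2,\sqrt p)$. Then $p<\zeta<1$ and
\[
R^*(p)=2(1-\zeta)(1-p/\zeta).
\]
Fix a positive $\delta<\min(\gamma/3,(1-p/\zeta)/2)$. Let $r$ be a prime that is sufficiently large in terms of $p$ and $\delta$. The implied constants below depend only on $p$ and $\delta$. Put
\[
q=r^2,\qquad b=\lceil\log_2q\rceil,\qquad m=\Big\lceil\frac{b}{2(1-\zeta)}\Big\rceil\ge b .
\]
Take the code of Theorem~\ref{thm:outer} with $k=\lfloor(1-p/\zeta-\delta)N\rfloor\ge3G$. Inject $\F_q$ into $\F_2^b$, and encode each symbol by the matrix of Lemma~\ref{lem:innergen}. The binary code has rate at least $(1-\delta)(k-2G)(\log_2q)/(mN)$. As $r$ grows, this tends to
\[
(1-\delta)(1-p/\zeta-\delta)\cdot2(1-\zeta)\ge R^*(p)-2\delta .
\]
So the rate is at least $R^*(p)-\gamma$.

Suppose that a fraction $z_i$ of block $i$ is erased, where $\sum_iz_i\le pN$. Let $\ell_i$ be the number of symbols consistent with the remaining bits of that block. We may assume $\ell_i\ge1$. By Lemma~\ref{lem:innergen},
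\[
\log_2\ell_i\le\big(b-(1-z_i)m\big)_++2\sqrt m .
\]
Take $u=1$ and $d=\lfloor\delta r/16\rfloor$, so that $\log_2d=b/2-O(1)$. Then
\[
\log_2(d/\ell_i)\ge\psi(z_i)-O(\sqrt b),\qquad\text{where}\quad\psi(z)=\min\big(b/2,\ (1-z)m-b/2\big).
\]
The function $\psi$ is concave, with $\psi(0)=b/2$ and $\psi(\zeta)\ge0$. Hence $\psi(z)_+\ge(b/2)(1-z/\zeta)$ for $z\le\zeta$. The same inequality is trivial for $z>\zeta$. After division by $N\ln2$, the left side of~\eqref{eq:cond} is therefore at least
\[
\frac b2\Big(1-\frac p\zeta\Big)-O(\sqrt b),
\]
while the right side is at most
\[
\frac b2\Big(1-\frac p\zeta-\delta\Big)+O(1).
\]
So~\eqref{eq:cond} holds once $r$ is large enough, and Theorem~\ref{thm:outer} finds the list in polynomial time.
\end{proof}

\begin{remark}
The factor two in the redundancy comes from the term $7dG$ in~\eqref{eq:cond}, which limits $d$ to roughly the ratio of the length to the genus. By the Drinfeld--Vl\u{a}du\c{t} bound, this ratio is asymptotically below $\sqrt q$. So an outer symbol of redundancy, which costs $\log_2q$ bits, resolves only about $\frac12\log_2q$ bits of uncertainty. A different choice of curves would not remove this loss from our argument.
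\end{remark}

\section{Conclusion}
We have constructed explicit binary codes that can be list decoded from erasures in polynomial time, with rate $\Omega(\eps^2\log(1/\eps))$ for a $1-\eps$ fraction of erasures, and with redundancy at most about $2p$ for a $p$ fraction. Both results rest on an outer decoder that makes use of partial information about many symbols at once. Several questions remain.
\begin{enumerate}
\item Can one achieve rate $\eps^{2-c}$ for some $c>0$ when $\eps$ is constant? When the surviving bits are spread evenly, our decoder needs a constant number of them for each outer symbol. This is why it gains only a logarithmic factor.
\item Can our parameters be achieved by binary \emph{linear} codes? Lemma~\ref{lem:jets} needs the characteristic to exceed the number of derivatives, so we cannot work in characteristic two.
\item Can explicit binary codes reach capacity with constant list size, either for erasures or, as asked in~\cite{LW21}, for bit flips?
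\end{enumerate}

\appendix

\section{A high-rate list-recoverable code over a fixed alphabet}\label{app:pre}
We prove Lemma~\ref{lem:pre} by concatenating a folded Reed--Solomon code with a short inner code, as in~\cite{GR08}. In the following fact, the algorithm is from~\cite{GR08,GW13} and the constant list size is from~\cite{KRSW18}.

\begin{fact}\label{fact:frs}
For every $\eta\in(0,1)$ and $\ell'\ge1$ there are constants $s$ and $L$ with the following property. Let $M'\ge1$, and let $q'>sM'$ be a prime. The $s$-folded Reed--Solomon code in $(\F_{q'}^s)^{M'}$ of dimension $\lfloor(1-\eta)sM'\rfloor$ over $\F_{q'}$ has at most $L$ codewords in every box with sides of size at most $\ell'$. These codewords can be found deterministically in time polynomial in $q'$.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:pre}]
Put $\sigma=|\Sigma|$, $\ell=\lfloor\sigma^\eta\rfloor$ and $\ell'=\lceil2\ell/\eta\rceil$.

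For an integer $m$, choose $K=\lfloor\sigma^{(1-2\eta)m}\rfloor$ words of $\Sigma^m$ independently and uniformly. Count the pairs consisting of a box with sides of size $\ell$ and a set of $\ell'$ indices whose words all lie in that box. The expected number of pairs is at most
\[
\sigma^{\ell m}\big(K(\ell/\sigma)^m\big)^{\ell'}\le\sigma^{(\ell-\eta\ell')m}<1 .
\]
There are only $2^{O(m)}$ possible pairs. So the method of conditional expectations, fixing one word at a time, finds a choice with no such pair in time $2^{O(m)}$. Every box with sides of size at most $\ell$ then contains fewer than $\ell'$ of the words, counted with multiplicity. In particular, at least $K/\ell'$ of the words are distinct. They form the inner code.

Let $s$ be given by Fact~\ref{fact:frs}, and let $q'$ be a prime in $(sM,2sM]$. Let $m$ be the least integer for which $K/\ell'\ge(q')^s$, so that $m=\Theta(\log M)$. Take the folded Reed--Solomon code of length $M'=\lfloor M/m\rfloor$, encode its symbols injectively by inner codewords, and pad with a fixed letter to length $M$. This takes time polynomial in $M$. The rate is $(1-\eta)(1-2\eta)-o(1)$, which is at least $1-4\eta$ for large $M$.

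Given a box with sides of size at most $\ell$, find by exhaustive search the fewer than $\ell'$ outer symbols that are consistent with each inner block. Then apply the algorithm of Fact~\ref{fact:frs}, and keep the codewords that lie in the box.
\end{proof}

\end{document}
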